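\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Defi}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Non-uniqueness for the $3D$ axisymmetric Euler equations]{Non-uniqueness for the $3D$ axisymmetric Euler equations with vorticity in every $L^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Axisymmetric swirl-free solutions of the $3D$ incompressible Euler equations with bounded, compactly supported relative vorticity are unique. We show that uniqueness fails, without external force, if the relative vorticity merely lies in $L^p$ for all $p<\infty$. There is one relative vorticity, singular along a single circle, whose sum with any bounded and compactly supported one gives rise to a continuum of global solutions. These are axisymmetric and swirl-free, are H\"older continuous with every exponent below one, and satisfy the local energy equality. In particular, such initial data are dense. The proof follows the phase of an unstable mode through a nested sequence of almost resonant vortex rings.
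\end{abstract}

\maketitle

\section{Introduction}
Whether the initial velocity determines the motion of an ideal fluid depends on the regularity required of that motion. Lipschitz solutions of the Euler equations are unique, whereas bounded solutions need not be, even if they satisfy the local energy inequality~\cite{DLS}. The range in between is most accessible for symmetric flows, in which a transported scalar provides global bounds.

We study the Cauchy problem
\begin{align}\label{euler}
\begin{cases}
\partial_t v+\dv(v\otimes v)+\nabla\pi=0\\
\dv v=0\\
v(\cdot,0)=v^0
\end{cases}
\end{align}
in $\R^3$ for axisymmetric swirl-free velocities, which in cylindrical coordinates $(r,\theta,z)$ take the form $v=v_r(r,z,t)e_r+v_z(r,z,t)e_z$. For such fields $\curl v=r\xi e_\theta$, and the \emph{relative vorticity} $\xi$ formally satisfies
\begin{equation}\label{transport}
\partial_t\xi+v\cdot\nabla\xi=0 .
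\end{equation}
Ukhovskii and Yudovich~\cite{UY} proved global well-posedness in a class which contains all flows with bounded and compactly supported $\xi$. At the other end of the scale, Brkic and Wiedemann~\cite{BW} showed that axisymmetry does not restore uniqueness of admissible weak solutions. By convex integration they constructed a datum with infinitely many axisymmetric swirl-free admissible solutions on a short time interval. Their solutions are bounded, but come with no continuity in space and no control of the vorticity. Without axisymmetry, convex integration reaches H\"older exponents below $\frac13$, also in the plane~\cite{GR}. It also applies to certain data in $W^{1,p}$~\cite{Men,CZZ}, but the solutions are then not known to remain in that space.

This leaves two questions:
\begin{itemize}
\item \emph{Non-uniqueness at the edge of the well-posedness class}: Can the result of~\cite{BW} hold for global solutions which conserve energy and transport a relative vorticity lying in every $L^p$, $p<\infty$?
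\item \emph{Persistence of non-uniqueness}: Does this require finely tuned data, or can it survive the addition of an arbitrary regular flow?
\end{itemize}
We answer both with one construction.

\begin{thm}\label{main}
There is a compactly supported axisymmetric function $\xi^\sharp$, smooth away from one circle and with $\|\xi^\sharp\|_{L^p}\le e^{Cp}$ for all $1\le p<\infty$, which has the following property. Let $\xi^\flat$ be any bounded axisymmetric function with compact support, let $c>0$, and let $v^0\in L^2(\R^3;\R^3)$ be the swirl-free velocity with relative vorticity $\xi^\flat+c\,\xi^\sharp$. Then there is a family of global axisymmetric swirl-free weak solutions of~\eqref{euler} such that:
\begin{enumerate}[(i)]
\item each of them lies in $C([0,\infty);W^{1,p}(\R^3))$ for all $2\le p<\infty$, and hence in $C([0,\infty);C^{\beta}(\R^3))$ for all $\beta<1$;
\item each of them satisfies the local energy equality, and its relative vorticity is a renormalized solution of~\eqref{transport};
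\item for every $T>0$, their restrictions to $[0,T]$ form a set with the cardinality of the continuum.
\end{enumerate}
\end{thm}

\begin{thm}\label{dense}
The initial velocities admitting a family with properties (i)--(iii) are dense among the axisymmetric swirl-free solenoidal fields in $L^2(\R^3)$, and likewise in $W^{1,p}(\R^3)$ for each $2\le p<\infty$.
\end{thm}

The ranges of exponents cannot be enlarged: uniqueness holds for $p=\infty$ by~\cite{UY}, and for Lipschitz velocities by the usual energy estimate. We do not, however, determine the critical growth of $\|\xi\|_{L^p}$ as $p\to\infty$. The bound $e^{Cp}$ is far above the logarithmic growth allowed in Yudovich's planar uniqueness criterion~\cite{Yud}.

Let us describe the proof. In Section~\ref{sec2} we pass to coordinates in which~\eqref{transport} is, near a fixed circle, a small perturbation of the $2D$ vorticity equation. The function $\xi^\sharp$ is a sum of copies of one unstable planar vortex, of sizes $\ell_q\to0$ and strengths $\sigma_q=(1+\eta)^q$. We truncate this sum at $q=N$ and excite the unstable mode of the last vortex with a phase $\alpha$. As a vortex breaks up, its quadrupole field excites the next larger one, and the delays are summable. Section~\ref{sec3} controls each vortex up to its breakup.

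Two difficulties arise. First, almost nothing is known about a vortex after its breakup, and its later field might cancel the excitation it has caused. We take $\eta$ small, so that consecutive vortices are almost resonant. The contribution of the linear stage then gains a factor $1/\eta$ and dominates the rest. Secondly, curvature and the flow $\xi^\flat$ act on all vortices, so we have no stationary solution with which to compare. We distinguish solutions by their phase instead. In Section~\ref{sec4} we show that the amplitude of the $q$-th vortex winds once around zero as $\alpha$ runs through the circle, however large $N$ is. The loops of approximate solutions therefore cannot shrink to a point.

The closest results concern the planar equations. Vishik~\cite{Vis} proved non-uniqueness for $L^p$ vorticity with an external force, and Albritton, Bru\'e and Colombo~\cite{ABC} placed his vortex in the cross-section of a ring to treat the forced Navier--Stokes equations. Very recently the force was removed for the $2D$ Euler equations by Choi~\cite{Choi}, by Coiculescu~\cite{Coi}, and by Hou, Qin, Song and Zhang~\cite{HQSZ1}, each of whom constructs two solutions from a special datum. In~\cite{Choi,Coi} the vorticity lies in all $L^p$, $p<\infty$, and~\cite{HQSZ2} identifies the sharp growth of the $L^p$ norms within a class of vortex arrays. The scheme of perturbing a truncated array at its finest scale and letting each unstable structure excite the next appears in~\cite{HQSZ1,HQSZ2}; see also the compactness criterion in~\cite{Coi}. For axisymmetric swirl-free Navier--Stokes flows we refer to~\cite{CIJP}. To our knowledge, Theorem~\ref{main} is the first non-uniqueness result for the unforced axisymmetric swirl-free Euler equations in which the solutions have $L^p$ vorticity. We are not aware of its stability under arbitrary bounded perturbations even in the plane. Our vortex is a smoothed version of the shielded vortex studied by Flierl~\cite{Fl}, and the smoothing follows an idea of Castro, Faraco, Mengual and Solera~\cite{CFMS}. None of the non-uniqueness theorems above is used in the proof.

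\section{Weak solutions of the $3D$ axisymmetric swirl-free Euler equations and the $2D$ Biot--Savart law}\label{sec2}
For an axisymmetric function $\xi$ with compact support, let $v[\xi]$ be the decaying solenoidal field with curl $r\xi e_\theta$. We write $\mathbb H=\{(r,z):r>0\}$.

\begin{Defi}
Let $\xi^0$ be axisymmetric, compactly supported and in $L^p$ for all $p<\infty$. A weak solution $v=v[\xi]$ of~\eqref{euler} on $\R^3\times[0,\infty)$ with $v^0=v[\xi^0]$ is called \emph{conservative} if the following hold.
\begin{enumerate}[(i)]
\item $\xi\in C([0,\infty);L^p)$ for all $p<\infty$, its support is bounded on bounded time intervals, and it is a renormalized solution of~\eqref{transport}.
\item With $\pi=(-\Delta)^{-1}\dv\dv(v\otimes v)$, we have
\begin{equation}\label{lee}
\partial_t\frac{|v|^2}{2}+\dv\left[\left(\frac{|v|^2}{2}+\pi\right)v\right]=0
\end{equation}
in the sense of distributions.
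\end{enumerate}
\end{Defi}

By the Calder\'on--Zygmund inequality, conservative solutions have properties (i) and (ii) of Theorem~\ref{main}. They are admissible in the sense of~\cite{BW}.

We use two classical results. First, every $\xi^0\in C_c^\infty(\mathbb H)$ generates a global smooth solution, which depends continuously on $\xi^0$; see~\cite{UY} and~\cite[Chapters 3 and 4]{MB}. Secondly, let $v$ be bounded, solenoidal and in $L^\infty(0,T;W^{1,2})$. Then~\eqref{transport} has, for data in $L^2$, a unique solution in $L^\infty(0,T;L^2)$. This solution is renormalized, and it is continuous in time with values in each $L^p$, $p<\infty$, containing the datum. If bounded smooth solenoidal fields converge uniformly to $v$ and the data converge in $L^p$, then the solutions converge in $C([0,T];L^p_{loc})$~\cite[Section II]{DL}.

Let $\mathcal X=C([0,\infty);L^2\cap L^\infty(\R^3))$, with the metrizable topology of uniform convergence on bounded time intervals.

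\begin{lem}\label{compact}
Consider data in $C_c^\infty(\mathbb H)$ which are supported in a fixed ball and bounded in each $L^p$, $p<\infty$. On bounded time intervals, the corresponding solutions are uniformly bounded and their vorticities are supported in a fixed ball. The solutions form a relatively compact subset of $\mathcal X$. If a sequence of these data converges to $\xi^0$ in each $L^p$, $p<\infty$, then every limit point of the solutions is a conservative solution with datum $\xi^0$.
\end{lem}
\begin{proof}
The $L^p$ norms of $\xi$ are conserved. If $\xi(t)$ is supported in the centred ball of radius $R(t)$, the Biot--Savart law gives
\[
\|v\|_{L^\infty}\le C\|r\xi\|_{L^2\cap L^4}\le CR(t)\|\xi(0)\|_{L^2\cap L^4}.
\]
So $R$ grows at most exponentially. On bounded time intervals, $v$ is therefore bounded in $W^{1,p}$ and $\partial_tv$ in $L^p$, for $2\le p<\infty$. Moreover $v$ decays uniformly like the inverse square of the distance. The Arzel\`a--Ascoli theorem gives compactness in $\mathcal X$. Along a convergent sequence the pressures converge in $L^2$, so that~\eqref{euler},~\eqref{transport} and~\eqref{lee} pass to the limit. The remaining properties follow from~\cite{DL}.
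\end{proof}

We now introduce the coordinates
\[
x=(x_1,x_2)=\left(z,\tfrac12(r^2-1)\right),\qquad dx=r\,dr\,dz ,
\]
in which the circle $\{r=1,z=0\}$ is the origin. Equation~\eqref{transport} becomes $\partial_t\xi+u[\xi]\cdot\nabla\xi=0$, where the planar field $u[\xi]=(v_z,rv_r)$ is divergence-free in $x$. We identify $\R^2$ with $\C$, write $B_\rho(x)$ for discs and $B_\rho=B_\rho(0)$, and let $K(x)=x^\perp/(2\pi|x|^2)$. The following link to the planar equations is verified in the appendix.

\begin{lem}\label{kernel}
There is $\delta_0>0$ such that, for bounded $\xi$ supported in $B_{\delta_0}$ and $x\in B_{\delta_0}$,
\[
u[\xi](x)=K*\xi(x)+\int\mathcal E(x,x')\xi(x')\,dx',
\]
where
\[
|\mathcal E(x,x')|+|x-x'|\,|\nabla_x\mathcal E(x,x')|\le C\,\frac{(|x|+|x'|)^{1/2}}{|x-x'|}.
\]
\end{lem}

Our datum is built from three functions which will be fixed in Lemma~\ref{vortex}: a radial vortex $\Omega\in C_c^\infty(B_{5/4})$ with zero mean, an unstable mode $W\in C_c^\infty(B_{5/4};\C)$ with zero mean and zero first moments, and a compactly supported dual mode $W^*\in H^1(\R^2;\C)$. For a small $\eps>0$ we put $\eta=\eps^2$ and
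\begin{equation}\label{param}
\sigma_j=(1+\eta)^j,\quad \Lambda_j=\sigma_j^{\eta^2},\quad \kappa_j=\Lambda_j^{-4},\quad \ell_1=1,\quad \ell_{j+1}=\frac{\ell_j}{\Lambda_j},\quad T_j=\frac{\log\sigma_j}{10\,\sigma_j}.
\end{equation}
With the centres $c_j=-10\sum_{k\ge j}\ell_k\in\R\subset\C$ and a large integer $q_0$, we define
\begin{equation}\label{datum}
\xi^\sharp(x)=\sum_{j\ge q_0}(-1)^j\sigma_j\,\Omega\left(\frac{x-c_j}{\ell_j}\right).
\end{equation}
The terms have disjoint supports, which accumulate only at the origin. Since $\log(1/\ell_j)$ is a positive multiple of $j(j-1)$, we have $\|\xi^\sharp\|_{L^p}\le C\sum_j\sigma_j\ell_j^{2/p}\le e^{C'p}$, with $C'$ depending on $\eps$.

Given $\xi^\flat$, choose $\xi^\flat_N\in C_c^\infty(\mathbb H)$, uniformly bounded and supported in a fixed ball, which converge to $\xi^\flat$ in each $L^p$, $p<\infty$. Let $\mathsf R$ denote complex conjugation. For $N\ge q_0$ and $\alpha\in\mathbb S=\R/2\pi\mathbb Z$, let $v^{N,\alpha}$ be the smooth solution with initial relative vorticity
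\begin{equation}\label{approx}
\xi_N^\flat+\sum_{j=q_0}^N(-1)^j\sigma_j\,w_j^0\left(\mathsf R^j\frac{x-c_j}{\ell_j}\right),
\qquad
w_j^0=\begin{cases}\Omega& j<N\\ \Omega+2\Lambda_N^{-1}\re(e^{i\alpha}W)& j=N.\end{cases}
\end{equation}
These data converge to $\xi^\flat+\xi^\sharp$ in each $L^p$, $p<\infty$, uniformly in $\alpha$.

We usually suppress $N$ and $\alpha$. Transporting each term of~\eqref{approx} by the full velocity gives a decomposition $\xi=\xi_\flat+\sum_{j=q_0}^N\xi_j$. We call $\xi_j$ the \emph{$j$-th level} and set
\[
\xi_{<j}=\xi_\flat+\sum_{k<j}\xi_k,\qquad \xi_{>j}=\sum_{k>j}\xi_k .
\]
The centre of the $j$-th level is defined by $\dot X_j=u[\xi_{<j}](X_j,t)$, $X_j(0)=c_j$. The \emph{variables of level $j$} are $y$ and $\tau$, where
\[
x=X_j(t)+\ell_j\mathsf R^jy,\qquad \tau=\sigma_jt .
\]
In these variables we put
\begin{equation}\label{resc}
w_j=\Omega+\zeta_j=(-1)^j\sigma_j^{-1}\xi_j,\qquad g_j=(-1)^j\sigma_j^{-1}\xi_{>j},\qquad a_j=\int\zeta_jW^*\,dy .
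\end{equation}
Thus $a_j$ is the amplitude of the unstable mode of level $j$. Quantities belonging to level $j$ will be written as functions of $t$ or of $\tau$, as convenient. All of them depend continuously on $(t,\alpha)$.

The next theorem is the core of the paper. It is proved in Sections~\ref{sec3} and~\ref{sec4}.

\begin{thm}\label{winding}
One can fix $\eps$ and $q_0$ so that for every $\xi^\flat$ there is $q_1$ with the following property. For all $N\ge q\ge q_1$ there is a continuous function $t_q\colon\mathbb S\to[0,T_q]$ such that the loop $\alpha\mapsto a_q^{N,\alpha}(t_q(\alpha))$ has modulus at least $\eps^{3/2}$ and winding number one about the origin.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main}]
By the scaling $v\mapsto c\,v(\cdot,ct)$ we may assume $c=1$. The sets $\Gamma_N=\{v^{N,\alpha}:\alpha\in\mathbb S\}$ are compact and connected, and by Lemma~\ref{compact} they lie in one compact subset of $\mathcal X$. A subsequence, to which we restrict from now on, converges in the Hausdorff metric to a compact connected set $\Gamma$. By Lemma~\ref{compact}, $\Gamma$ consists of conservative solutions with datum $\xi^\flat+\xi^\sharp$.

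Fix $T>0$. The restrictions of the elements of $\Gamma$ to $[0,T]$ form a compact connected metric space. Such a space is either a point or has the cardinality of the continuum. Suppose that it is a point $v$, and choose $q\ge q_1$ with $T_q\le T$.

For any sequence $\alpha_N$ we then have $v^{N,\alpha_N}\to v$ uniformly on $\R^3\times[0,T_q]$. By~\cite{DL}, the uniformly bounded functions $\xi_q$ and $\xi_{<q}$ converge in $C([0,T_q];L^p)$, $p<\infty$, to the unique solutions of~\eqref{transport} with velocity $v$ and the limiting data. Hence $v[\xi_{<q}]$ converges uniformly. Its limit has bounded, compactly supported vorticity and is thus log-Lipschitz, so that $X_q$ converges uniformly to the unique trajectory of the limit field. It follows that $a_q^{N,\alpha_N}$ converges uniformly on $[0,T_q]$ to a continuous function $a_\infty$ which does not depend on the sequence $\alpha_N$. For some large $N$ we therefore have
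\[
|a_q^{N,\alpha}(t)-a_\infty(t)|<\tfrac12\eps^{3/2}\qquad\text{for all }\alpha\in\mathbb S,\ t\in[0,T_q].
\]
By Theorem~\ref{winding}, the loop $a_\infty\circ t_q$ avoids the origin and has winding number one. But $t_q(\mathbb S)$ is an interval on which $a_\infty$ does not vanish, so this loop is contractible in $\C\setminus\{0\}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dense}]
Solenoidal $C_c^\infty$ fields are dense in the solenoidal fields of $L^2$ and of $W^{1,p}$. Averaging over the rotations about the axis and the reflections in planes containing it, we see that the same holds within the axisymmetric swirl-free class. A smooth field of this class with compact support has a bounded relative vorticity $\xi^\flat$. Now apply Theorem~\ref{main} and let $c\to0$.
\end{proof}

\section{An unstable vortex and suitable majorants for the rescaled equations}\label{sec3}
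From now on, $C$ and the $O$-notation refer to absolute constants. We choose $\eps$ small compared with these. Constants $C_\eta$ may depend on $\eps$, and $q_0$ is large compared with them. Finally, $A$ denotes constants which may also depend on $q_0$ and $\xi^\flat$, and $q_1$ is large compared with $A$. Nothing depends on $N$ or $\alpha$. In particular,~\eqref{param} allows us to assume
\begin{equation}\label{large}
\frac{1+\sigma_jT_j}{\Lambda_j}\le\eps,\qquad \sigma_j(T_j-T_{j+1})\ge\frac{\eta}{20}\log\sigma_j>24\log\Lambda_j\qquad\text{for }j\ge q_0 .
\end{equation}

Let $\Hs$ be the space of complex $\zeta\in H^{-1}(\R^2)$ supported in $\overline{B_2}$. For a radial $\Omega\in C_c^\infty(B_{5/4})$ with zero mean, the velocity $V=K*\Omega$ is tangential and vanishes outside $B_{5/4}$. The linearized Euler operator is
\[
L\zeta=-V\cdot\nabla\zeta-(K*\zeta)\cdot\nabla\Omega .
\]
With $y=\rho e^{i\varphi}$, we say that a function has \emph{mode $m$} if it is of the form $h(\rho)e^{im\varphi}$. We write $Q(\zeta)=\int\bar y^2\zeta\,dy$ for the quadrupole moment. The next lemma is proved in the appendix.

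\begin{lem}\label{vortex}
There exist such a vortex $\Omega$, a number $\lambda\in\C$ with $\gamma=\re\lambda\in(\frac16,\frac15)$, a function $W\in C_c^\infty(B_{5/4};\C)$ of mode $2$ and a compactly supported $W^*\in H^1$ such that $L$ generates a $C_0$-group on $\Hs$ and, with $a(\zeta)=\int\zeta W^*dy$:
\begin{enumerate}[(i)]
\item $LW=\lambda W$, $a(W)=Q(W)=1$, $a(\overline W)=Q(\overline W)=0$, and $a(e^{\tau L}\zeta)=e^{\lambda\tau}a(\zeta)$.
\item For real $\zeta$, the remainder $\zeta^s=\zeta-2\re(a(\zeta)W)$ satisfies
\[
\|(e^{\tau L}\zeta)^s\|_\Hs\le Ce^{\tau/8}\|\zeta\|_\Hs\qquad\text{for }\tau\ge0 .
\]
\item There is $\beta_0\ne0$ such that, for all bounded real $g$ with compact support outside $B_3$,
\[
-a\big((K*g)\cdot\nabla\Omega\big)=\beta_0\int y^{-2}g(y)\,dy .
\]
\end{enumerate}
\end{lem}

Our first tool compares a weakly forced vortex with a scalar linear equation. As in the nonlinear instability theory of~\cite{BGS,Lin}, the semigroup controls the velocity and the transport equation recovers the lost derivative.

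\begin{lem}\label{majorant}
There are absolute constants $\eps_0,C_0>0$ with the following property. Let $w=\Omega+\zeta$ be a smooth real solution of
\[
\partial_\tau w+(K*w+b)\cdot\nabla w=0
\]
on $[0,\tau_1]$, supported in $\overline{B_2}$, with $\supp w(0)\subset B_{5/4}$. Here $b$ is smooth and divergence-free near $\overline{B_2}$. Let $f$ be continuous with $|b|\le f(\tau)$ in $B_2$, and let $P$ satisfy
\[
P'=\gamma P+f,\qquad \|\zeta(0)\|_{L^4}\le P(0),\qquad P(\tau_1)\le\eps_0 .
\]
Then on $[0,\tau_1]$ we have $\supp w\subset B_{3/2}$, $\|\zeta\|_{L^4}\le C_0P$, and
\begin{gather}
\frac{d}{d\tau}a(\zeta)=\lambda a(\zeta)-a(b\cdot\nabla\Omega)+O\big(P(P+f)\big),\label{amp}\\
\|\zeta^s(\tau)\|_\Hs\le Ce^{\tau/8}P(0)+C\int_0^\tau e^{(\tau-s)/8}(f+P^2)\,ds .\label{stable}
\end{gather}
\end{lem}
\begin{proof}
The function $e^{-\gamma\tau}P$ is nondecreasing, and therefore
\begin{equation}\label{elem}
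\int_0^\tau(P+f)\,ds\le\frac{P(\tau)}{\gamma},\qquad \int_0^\tau e^{\gamma(\tau-s)}P(P+f)\,ds\le\frac{P(\tau)^2}{\gamma}.
\end{equation}
Adding an arbitrarily small multiple of $e^{\gamma\tau}$ to $P$, we may assume $P(0)>0$ and $P\le2\eps_0$. With $\tilde b=K*\zeta+b$, the equation can be written in the two forms
\begin{equation}\label{two}
\partial_\tau\zeta=L\zeta-b\cdot\nabla\Omega-\dv(\tilde b\zeta),\qquad
\partial_\tau\zeta+(V+\tilde b)\cdot\nabla\zeta=-\tilde b\cdot\nabla\Omega .
\end{equation}
Suppose that $\|\zeta\|_{L^4}\le C_0P$ on $[0,\tau]$, where $C_0\ge2$. Then
\[
\|\dv(\tilde b\zeta)\|_\Hs\le\|\tilde b\zeta\|_{L^2}\le CC_0^2P(P+f).
\]
Lemma~\ref{vortex} gives $\|e^{\tau L}\|\le Ce^{\gamma\tau}$. So Duhamel's formula and~\eqref{elem} yield $\|\zeta\|_\Hs\le C(1+C_0^2\eps_0)P$ on $[0,\tau]$. The map $\zeta\mapsto K*\zeta$ is compact from $L^4(B_2)$ to $C(\overline{B_2})$, and $L^4(B_2)$ embeds into $\Hs$. By Ehrling's lemma, for every $\delta>0$,
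\[
\|K*\zeta\|_{L^\infty(B_2)}\le\delta\|\zeta\|_{L^4}+C_\delta\|\zeta\|_\Hs .
\]
The second form in~\eqref{two} now gives
\[
\|\zeta(\tau)\|_{L^4}\le P(0)+C\int_0^\tau\|\tilde b\|_{L^\infty(B_2)}\,ds\le\big(C\delta C_0+C_\delta(1+C_0^2\eps_0)\big)P(\tau).
\]
We choose $\delta$, then $C_0$, then $\eps_0$ so that the last expression is at most $\frac12C_0P(\tau)$. By continuity, $\|\zeta\|_{L^4}\le C_0P$ on $[0,\tau_1]$. The first form in~\eqref{two} and Lemma~\ref{vortex} then give~\eqref{amp} and~\eqref{stable}. Since $V$ is tangential, particles move radially by at most $C\int(P+f)\,ds\le C\eps_0<\frac14$.
\end{proof}

We return to the solutions $v^{N,\alpha}$, with $N\ge q_1$. In the variables of level $j$, the smaller levels start near the point $10\in\C$.

\begin{Defi}[Majorants]\label{defmaj}
For $q_0\le j\le N$ let
\[
F_j=\max_{|y-10|=3}|K*g_j|,\qquad n_j=A\sigma_j^{-1/3},\qquad S_j=\sum_{q_0\le k<j}P_k ,
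\]
where $P_j$ is defined recursively by
\begin{equation}\label{Pj}
\frac{dP_j}{dt}=\sigma_j(\gamma P_j+f_j),\qquad f_j=F_j+C_1S_j+n_j ,
\end{equation}
with $P_j(0)=0$ for $j<N$ and $P_N(0)=2\|W\|_{L^4}\Lambda_N^{-1}$. The absolute constant $C_1\ge1$ and the constant $A$ in $n_j$ are fixed in the next proof. For $q_1\le q\le N$ we set
\[
t_q=\max\{t\in[0,T_q]:S_q(t)+P_q(t)\le\eps\}.
\]
\end{Defi}

The function $S_q+P_q$ is continuous in $(t,\alpha)$, strictly increasing in $t$, and initially less than $\eps$. So $t_q$ is continuous in $\alpha$. Also $t_{q+1}\le t_q$. For $j<N$, let $Y_j$ be the position of $X_{j+1}$ in the variables of level $j$. Statements about $g_j$ and $Y_j$ are void for $j=N$, where $g_N=0$.

\begin{lem}\label{geometry}
Let $q_1\le q\le N$, $q_0\le j\le q$ and $t\le t_q$. Then $\supp w_j\subset B_{3/2}$ and $\supp g_j\cup\{Y_j\}\subset B_{C\eps}(10)$. In $B_{20}$, the functions $w_j$ and $g_j$ are transported by the divergence-free field
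\begin{equation}\label{field}
K*w_j+b_j,\qquad b_j=K*g_j+U_j+E_j ,
\end{equation}
where $\overline{U_j}$ is holomorphic, $|U_j|+|\nabla U_j|\le C_1S_j$ and $|E_j|\le n_j$. Moreover
\begin{equation}\label{Y}
\left|\frac{dY_j}{d\tau}-(K*\zeta_j+U_j)(Y_j)\right|\le n_j ,
\end{equation}
and Lemma~\ref{majorant} applies to $(w_j,b_j,f_j,P_j)$.
\end{lem}
\begin{proof}
The flow preserves area in $x$, so $\|\xi_k\|_{L^\infty}\le C\sigma_k$ and $\|\xi_k\|_{L^1}\le C\sigma_k\ell_k^2$ at all times. Consequently
\begin{equation}\label{crude}
\int\frac{|\xi_k(x')|}{|x-x'|}\,dx'\le C\sigma_k\ell_k,\qquad \|g_j\|_{L^1}\le C\Lambda_j^{-2},\qquad \|K*g_j\|_{L^\infty}\le C\Lambda_j^{-1}.
\end{equation}
By Lemma~\ref{compact} and its proof, for $t\le1$ all fields $u[\xi]$ and $u[\xi_{<k}]$ are bounded by $A$ in $B_{\delta_0}$, and $u[\xi_\flat]$ is log-Lipschitz there with constant $A$. Thus, for $t\le T_{q_1}$, the point $X_k$ and the support of $\xi_k$ lie within $C\ell_k+At$ of the origin, and Lemma~\ref{kernel} is applicable.

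We argue by continuity. Consider an interval $[0,t']\subset[0,t_q]$ on which
\begin{equation}\label{boot}
\supp w_j\subset\overline{B_2},\qquad \supp g_j\cup\{Y_j\}\subset\overline{B_1(10)}\qquad\text{for all }q_0\le j\le q .
\end{equation}
Let $k<j$. The support of $\xi_j$ is contained in that of $\xi_{>k}$, since the levels stay disjoint. So the disc $B_{20}$ of level $j$, viewed in the variables of level $k$, lies in $B_2(10)$. It has distance at least $6\ell_k$ from $\supp\xi_k$.

The transporting field in the variables of level $j$ is $(\sigma_j\ell_j)^{-1}\mathsf R^j(u[\xi]-\dot X_j)$. Because $K(\mathsf Ry)=-\mathsf RK(y)$, it has the form~\eqref{field} with
\[
U_j=(\sigma_j\ell_j)^{-1}\mathsf R^j\sum_{q_0\le k<j}\big(K*\xi_k(x)-K*\xi_k(X_j)\big).
\]
The error $E_j$ has three parts, which after division by $\sigma_j\ell_j$ are bounded as follows.
\begin{itemize}
\item The difference $u[\xi_\flat](x)-u[\xi_\flat](X_j)$ contributes at most $A\sigma_j^{-1}\log(1/\ell_j)$.
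\item For $k<j$ we integrate $\mathcal E(x,\cdot)-\mathcal E(X_j,\cdot)$ against $\xi_k$. By the bound on $\nabla_x\mathcal E$, this contributes at most
\[
A\sigma_j^{-1}\sum_{k<j}\sigma_k(\ell_k+t)^{1/2}\le A(\sigma_j^{-1}+t^{1/2}).
\]
\item For $k\ge j$ we integrate $\mathcal E(x,\cdot)$ against $\xi_k$. By~\eqref{crude}, this contributes at most $A(\ell_j+t)^{1/2}$.
\end{itemize}
Since $t\le T_j$ and $\log(1/\ell_j)$ is quadratic in $j$, the sum is at most $A\sigma_j^{-1/3}$. This fixes $n_j$. The point $X_{j+1}$ moves with the same field without the contributions of $\xi_{>j}$, and $K*\Omega$ vanishes outside $B_2$. This gives~\eqref{Y}.

For the same reason, only $\zeta_k$ contributes to the $k$-th term of $U_j$. Hence $|U_j|+|\nabla U_j|\le C_2\sum_{k<j}\|\zeta_k\|_{L^4}$ in $B_{20}$, with a numerical constant $C_2\ge1$. We set $C_1=C_2C_0$. The function $\overline{K*g_j}$ is holomorphic outside $\overline{B_1(10)}$ and vanishes at infinity, so $|K*g_j|\le F_j$ in $B_2$. By induction on $j$, we obtain $|U_j|+|\nabla U_j|\le C_1S_j$, then $|b_j|\le f_j$ in $B_2$, and then the conclusions of Lemma~\ref{majorant} for level $j$.

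Finally, $Y_j$ and the particles in $\supp g_j$ start within $C\Lambda_j^{-1}$ of $10$ and have speed at most $C(\Lambda_j^{-1}+P_j+f_j)$. By~\eqref{large} and~\eqref{elem} they remain in $B_{C\eps}(10)$. We have improved~\eqref{boot}, which therefore holds on $[0,t_q]$.
\end{proof}

The second tool describes the action of the smaller levels on level $j$. Let
\[
M_{j,m}=\int(y-Y_j)^mg_j\,dy,\qquad H_j=\sum_{m\ge2}|M_{j,m}| .
\]
Note that $M_{j,0}=0$.

\begin{lem}\label{moments}
Let $q_1\le q\le N$, $q_0\le j\le q$ and $j<N$.
\begin{enumerate}[(i)]
\item For $T\le t_q$ and $\mu\ge\sigma_j/7$, write $\|h\|=\int_0^Te^{-\mu t}|h|\,dt$. Then
\[
\|M_{j,1}\|\le C\eps\|F_j\|+C\|n_j\|,\qquad \|F_j\|\le C\|H_j\|+C\|n_j\| .
\]
\item If $j<q$ and $t\le t_q$, or if $j=q$ and $t\le t_{q+1}$, then
\begin{gather*}
\big|M_{j,2}+(1+\eta)\kappa_jQ(\zeta_{j+1})\big|+\sum_{m\ge3}|M_{j,m}|\le C\kappa_j\big(F_{j+1}+\Lambda_j^{-1}\|\zeta_{j+1}\|_\Hs\big),\\
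H_j\le C\kappa_j\big(F_{j+1}+\|\zeta_{j+1}\|_\Hs\big).
\end{gather*}
\item If $q<N$ and $t_{q+1}\le t\le t_q$, then $H_q\le C\kappa_q\big(1+\sigma_q(t-t_{q+1})\big)^2$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\overline{K*g_j}(y)=\frac1{2\pi i}\int\frac{g_j(y')}{y-y'}\,dy'$. Expanding about $Y_j$ gives $F_j\le|M_{j,1}|+H_j$. By Cauchy's formula, every $\phi$ holomorphic near $\overline{B_3(10)}$ satisfies
\begin{equation}\label{cauchy}
\left|\int\phi\,g_j\,dy\right|\le CF_j\max_{|y-10|=3}|\phi| .
\end{equation}

(i) The moment $M_{j,1}=\int y\,g_j\,dy$ vanishes initially. Its $\tau$-derivative is the integral of the field~\eqref{field} against $g_j$. The self-interaction $\int(K*g_j)g_j\,dy$ vanishes because $K$ is odd. Applying~\eqref{cauchy} to $\phi=\overline{K*\zeta_j+U_j}$, we obtain
\[
\left|\frac{dM_{j,1}}{d\tau}\right|\le C(P_j+S_j)F_j+Cn_j\le C\eps F_j+Cn_j .
\]
Fubini's theorem gives the first estimate. The second follows from $F_j\le|M_{j,1}|+H_j$ by absorption.

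(ii) The space variable $y'$ of level $j+1$ is related to $y$ by $y-Y_j=\Lambda_j^{-1}\overline{y'}$, and $g_j(y)=-(1+\eta)(w_{j+1}+g_{j+1})(y')$. As $\Omega$ is radial,
\[
M_{j,m}=-(1+\eta)\Lambda_j^{-m-2}\int\overline{y'}^{\,m}(\zeta_{j+1}+g_{j+1})\,dy'\qquad\text{for }m\ge1 .
\]
The term containing $\zeta_{j+1}$ in the integral is at most $C3^m\|\zeta_{j+1}\|_\Hs$. By~\eqref{cauchy} at level $j+1$, the other is at most $C13^mF_{j+1}$. Summing over $m$ proves (ii).

(iii) Let $d$ be the distance from $Y_q$ of a particle in $\supp g_q$. At time $t_{q+1}$ we have $d\le11\Lambda_q^{-1}$, by Lemma~\ref{geometry} for level $q+1$. Afterwards~\eqref{field},~\eqref{Y} and~\eqref{crude} show that $d$ grows in $\tau$ at a rate at most
\[
C\Lambda_q^{-1}+2n_q+C(P_q+S_q)d .
\]
Here $n_q\le\Lambda_q^{-1}$ and $\int(P_q+S_q)\,d\tau\le C\eps$. So $d\le C\Lambda_q^{-1}(1+\sigma_q(t-t_{q+1}))\le\frac12$, and the bound on $\|g_q\|_{L^1}$ completes the proof.
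\end{proof}

The last tool says that the larger levels are still almost undisturbed when level $q$ breaks up. We shall use that $e^{\gamma\sigma_qT_q}\le\sigma_q^{1/50}$.

\begin{lem}\label{outer}
For $q_1\le q\le N$ and $T\le t_q$ we have $S_q(T)\le\Lambda_q^{-3}P_q(T)+\sigma_q^{-1/4}$.
\end{lem}
\begin{proof}
Let $\mu=\gamma\sigma_q$, $[h]=\sigma_q\int_0^Te^{-\mu t}h\,dt$ and $s_j=\sigma_j/\sigma_q$. For $j<q$, equation~\eqref{Pj} gives
\[
e^{-\mu T}P_j(T)+\gamma(1-s_j)[P_j]=s_j[f_j],
\]
where $1-s_j\ge\eta/2$. So $z_j=e^{-\mu T}S_j(T)+[S_j]$ satisfies $z_{q_0}=0$ and
\[
z_{j+1}\le z_j+C_\eta s_j\big(z_j+[F_j]+n_j\big).
\]
We have $\sum_{j<q}s_j\le1/\eta$ and $\sum_{j<q}s_jn_j\le C_\eta n_q$. The discrete Gronwall inequality therefore yields
\begin{equation}\label{zq}
z_q\le C_\eta(\Phi+n_q),\qquad \Phi=\sum_{q_0\le j<q}s_j[F_j].
\end{equation}
By Lemma~\ref{moments}(i) and (ii), $[F_j]\le C\kappa_j([P_{j+1}]+[F_{j+1}])+Cn_j$ for $j<q$. Summing, we get
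\[
\Phi\le C\kappa_{q_0}(z_q+\Phi)+C\kappa_q([P_q]+[F_q])+C_\eta n_q .
\]
Since $q_0$ is large depending on $\eta$, the first term can be absorbed by means of~\eqref{zq}. By~\eqref{Pj}, we have $[P_q]\le\sigma_qTe^{-\mu T}P_q(T)$ and $[F_q]\le e^{-\mu T}P_q(T)$. Altogether,
\[
S_q(T)\le C_\eta\kappa_q(1+\sigma_qT_q)P_q(T)+C_\eta n_q\sigma_q^{1/50},
\]
which implies the lemma for $q\ge q_1$.
\end{proof}

\section{Transfer of the phase from small to large vortices}\label{sec4}
We now prove Theorem~\ref{winding} in the following form, which is suited to induction.

\begin{thm}\label{cascade}
For $q_1\le q\le N$ and all $\alpha\in\mathbb S$:
\begin{enumerate}[(i)]
\item $t_q<T_q$ and $|a_q(t_q)|\ge\eps^{3/2}$;
\item $\displaystyle e^{\gamma\sigma_{q-1}t_q}P_q(0)+\sigma_q\int_0^{t_q}e^{\gamma\sigma_{q-1}(t_q-t)}f_q\,dt\le\eps^2$;
\item the loop $\alpha\mapsto a_q(t_q)$ has winding number one.
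\end{enumerate}
\end{thm}

Part (ii) says that level $q$ receives its excitation long before it breaks up, and grows freely in between.

\begin{proof}
We use downward induction on $q$. Throughout, time is measured in the variable $\tau=\sigma_qt$. We write $\tau_q=\sigma_qt_q$, $\Lambda=\Lambda_q$, $\kappa=\kappa_q$ and $\gamma'=\gamma/(1+\eta)\ge\frac17$. For $\tau\le\tau_q$, Lemma~\ref{outer} gives
\begin{equation}\label{noise}
\int_0^\tau e^{-\gamma s}(C_1S_q+n_q)\,ds\le\Lambda^{-2}e^{-\gamma\tau}P_q(\tau)+C\sigma_q^{-1/4}.
\end{equation}
Since $\kappa=\sigma_q^{-4\eta^2}$, we also have
\begin{equation}\label{tiny}
\sigma_q^{-1/4}e^{\gamma\tau_q}\le\sigma_q^{-1/5}\le\kappa .
\end{equation}

\smallskip
\textbf{Claim}: There are $\tau_*\le\min\{\tau_q,\sigma_qT_{q+1}\}$ and $Z\in\C$, both continuous in $\alpha$, such that $\kappa\le|Z|\le\Lambda^{-1}$, the loop $Z$ has winding number one,
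\begin{equation}\label{cl1}
P_q(\tau)\le C|Z|e^{\gamma(\tau-\tau_*)},\qquad a_q(\tau)=Ze^{\lambda(\tau-\tau_*)}\big(1+O(\eps^{1/2})\big)
\end{equation}
for $\tau_*\le\tau\le\tau_q$, and
\begin{equation}\label{cl2}
e^{\gamma'\tau_*}P_q(0)+\int_0^{\tau_q}e^{\gamma'(\tau_*-s)}F_q\,ds\le C|Z| .
\end{equation}

\smallskip
\emph{Step 1: The claim implies the theorem for $q$.} Since $|a_q|\le CP_q\le C\eps$, it follows from~\eqref{cl1} that
\begin{equation}\label{delay}
|Z|e^{\gamma(\tau_q-\tau_*)}\le1 .
\end{equation}
Hence $\tau_q-\tau_*\le24\log\Lambda$, and $t_q<T_q$ by~\eqref{large}. Thus $S_q+P_q=\eps$ at time $t_q$, and Lemma~\ref{outer} gives $P_q(t_q)\ge\eps/2$. Comparing the two parts of~\eqref{cl1}, we find $|a_q(t_q)|\ge\eps/C\ge\eps^{3/2}$. This proves (i).

By~\eqref{cl2} and~\eqref{delay}, the contribution of $P_q(0)$ and $F_q$ to the left side of (ii) is at most
\[
C|Z|e^{\gamma'(\tau_q-\tau_*)}\le C|Z|^{\eta/(1+\eta)}\le C\Lambda^{-\eta/(1+\eta)}.
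\]
By Lemma~\ref{outer}, the bound $P_q(s)\le e^{-\gamma(\tau_q-s)}$ and~\eqref{tiny}, the contribution of $C_1S_q+n_q$ is at most $C\Lambda^{-3}\tau_q+C\kappa$. Both bounds tend to zero as $q\to\infty$, which gives (ii). Finally, $\tau_q-\tau_*$ is a continuous real function on $\mathbb S$. So by~\eqref{cl1} the loops $a_q(t_q)$ and $Z$ are homotopic in $\C\setminus\{0\}$, and (iii) follows.

\smallskip
\emph{Step 2: The claim for $q=N$.} Take $\tau_*=0$ and $Z=a_N(0)=\Lambda^{-1}e^{i\alpha}$. As $F_N=0$, estimate~\eqref{cl2} is clear. From~\eqref{Pj} and~\eqref{noise} we get $e^{-\gamma\tau}P_N(\tau)\le C|Z|$ and then $\int_0^\tau e^{-\gamma s}f_N\,ds\le\eps|Z|$. Now~\eqref{amp} and~\eqref{elem} give $e^{-\lambda\tau}a_N(\tau)=Z+O(\eps|Z|)$.

\smallskip
\emph{Step 3: The resonance.} Let $q<N$, and assume the theorem for $q+1$. We put
\[
\tau_*=\sigma_qt_{q+1},\qquad a_*=a_{q+1}(t_{q+1}),\qquad \langle h\rangle=\int_0^{\tau_*}e^{\gamma(\tau_*-s)}h\,ds .
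\]
Then $\eps^{3/2}\le|a_*|\le C\eps$. Part (ii) for $q+1$ and the bound $P_{q+1}(s)\le\eps e^{-\gamma(\tau_*-s)}$ yield
\begin{equation}\label{hyp}
e^{\gamma\tau_*}P_{q+1}(0)+\langle f_{q+1}+P_{q+1}^2\rangle\le C\eps^2 .
\end{equation}
Since $(1+\eta)/8\le\frac17<\frac16<\gamma$, estimate~\eqref{stable} and Fubini's theorem give
\begin{equation}\label{stab2}
\langle\|\zeta_{q+1}^s\|_\Hs\rangle\le C\eps^2 .
\end{equation}
In the present time variable,~\eqref{amp} implies $a_{q+1}'=(1+\eta)\lambda a_{q+1}+O(f_{q+1}+P_{q+1}^2)$. Thus
\[
\frac{d}{ds}\left(e^{\lambda(\tau_*-s)}a_{q+1}\right)=\eta\lambda\,e^{\lambda(\tau_*-s)}a_{q+1}+O\left(e^{\gamma(\tau_*-s)}(f_{q+1}+P_{q+1}^2)\right).
\]
We integrate this identity, and also the corresponding lower bound for the derivative of $e^{\gamma(\tau_*-s)}|a_{q+1}|$. With~\eqref{hyp} and $\eta=\eps^2$, the result is
\begin{equation}\label{res}
\int_0^{\tau_*}e^{\lambda(\tau_*-s)}a_{q+1}\,ds=\frac{a_*}{\eta\lambda}+O(1),\qquad \langle|a_{q+1}|\rangle\le\frac{C|a_*|}{\eta}.
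\end{equation}

\smallskip
\emph{Step 4: The claim for $q<N$.} With $\beta_0$ from Lemma~\ref{vortex}, let $\beta_1=3\cdot10^{-4}\beta_0$ and
\[
Z=-\frac{(1+\eta)\beta_1}{\lambda}\,\frac{\kappa\,a_*}{\eta}.
\]
This loop has winding number one, and
\begin{equation}\label{Z}
C^{-1}\eps^{-1/2}\kappa\le|Z|\le C\eps^{-1}\kappa .
\end{equation}
In particular $\kappa\le|Z|\le\Lambda^{-1}$. Fix $\tau\in[\tau_*,\tau_q]$ and $\nu\in\{\gamma,\gamma'\}$. By~\eqref{stab2} and~\eqref{res} we have $\kappa\langle\|\zeta_{q+1}\|_\Hs\rangle\le C|Z|$. So Lemma~\ref{moments}(ii) and (iii), together with~\eqref{hyp}, show that
\begin{equation}\label{H}
\int_0^{\tau_*}e^{\nu(\tau_*-s)}H_q\,ds\le C|Z|,\qquad \int_{\tau_*}^{\tau}e^{\nu(\tau_*-s)}H_q\,ds\le C\kappa .
\end{equation}
Lemma~\ref{moments}(i) and~\eqref{tiny} then give
\begin{equation}\label{F}
\int_0^\tau e^{\nu(\tau_*-s)}F_q\,ds\le C|Z|,\qquad \int_0^\tau e^{\nu(\tau_*-s)}|M_{q,1}|\,ds\le C\eps|Z|+C\kappa\le C\kappa .
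\end{equation}
As $P_q(0)=0$, this proves~\eqref{cl2}. Inserting~\eqref{F} and~\eqref{noise} into~\eqref{Pj} and absorbing, we obtain the first part of~\eqref{cl1}. In turn,~\eqref{noise},~\eqref{elem} and~\eqref{Z} imply
\begin{equation}\label{rest}
\int_0^\tau e^{\gamma(\tau_*-s)}\big(S_q+n_q+P_q(P_q+f_q)\big)\,ds\le C\eps|Z|+C\kappa\le C\kappa .
\end{equation}

It remains to compute $a_q$. We apply Lemma~\ref{vortex}(iii) to $g_q$ and expand $y^{-2}$ about $Y_q=10+O(\eps)$. This gives
\[
-a(b_q\cdot\nabla\Omega)=\beta_1M_{q,2}+O\Big(|M_{q,1}|+\eps|M_{q,2}|+\sum_{m\ge3}|M_{q,m}|+S_q+n_q\Big).
\]
For $s\le\tau_*$, Lemma~\ref{moments}(ii) and the identity $Q(\zeta_{q+1})=a_{q+1}+Q(\zeta^s_{q+1})$ show that
\[
\big|M_{q,2}+(1+\eta)\kappa a_{q+1}\big|+\sum_{m\ge3}|M_{q,m}|\le C\kappa\big(F_{q+1}+\|\zeta_{q+1}^s\|_\Hs+\Lambda^{-1}\|\zeta_{q+1}\|_\Hs\big).
\]
By~\eqref{hyp} and~\eqref{stab2}, the integral $\langle\cdot\rangle$ of the right side is at most $C\kappa\eps^2+C\Lambda^{-1}|Z|\le C\kappa$. We now integrate~\eqref{amp} for level $q$, starting from $a_q(0)=0$. All other error terms, including the moments of order $m\ge2$ for $s\ge\tau_*$, contribute $O(\kappa)$ by~\eqref{Z}--\eqref{rest}. Using~\eqref{res}, we arrive at
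\[
e^{\lambda(\tau_*-\tau)}a_q(\tau)=-(1+\eta)\beta_1\kappa\int_0^{\tau_*}e^{\lambda(\tau_*-s)}a_{q+1}\,ds+O(\kappa)=Z+O(\kappa).
\]
Since $\kappa\le C\eps^{1/2}|Z|$, this is the second part of~\eqref{cl1}. All constants in the claim are absolute and enter the next step only through (i)--(iii), so the induction closes.
\end{proof}

\begin{rk}
The geometry of the equations enters only through Lemmas~\ref{compact} and~\ref{kernel}. With $\mathcal E=0$, the same proof gives Theorem~\ref{main} for the Euler equations in $\R^2$, for every bounded, compactly supported vorticity $\xi^\flat$ with zero mean. The rate $e^{Cp}$ reflects the errors $n_q$: they are only a negative power of $\sigma_q$, so the excitation must reach level $q$ within a time of order $\sigma_q^{-1}\log\sigma_q$.
\end{rk}

\section*{Appendix}

\subsection*{Expansion of the Axisymmetric Kernel}
\begin{proof}[Proof of Lemma~\ref{kernel}]
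The classical formula for the Stokes stream function, see~\cite[Section 2]{FS}, reads in our coordinates $u[\xi]=\nabla^\perp\int G(\cdot,x')\xi(x')\,dx'$, where
\[
G=-\frac{\sqrt{rr'}}{2\pi}\mathcal F(D),\qquad D=\frac{(r-r')^2+(z-z')^2}{rr'},
\]
and
\[
\mathcal F(s)=\int_0^\pi\frac{\cos\varphi\,d\varphi}{\sqrt{2(1-\cos\varphi)+s}} .
\]
This is the Legendre function of the second kind of degree $\frac12$, evaluated at $1+s/2$. Near $s=0$ it has the form $\mathcal F_1(s)\log s+\mathcal F_2(s)$, with $\mathcal F_1,\mathcal F_2$ analytic and $\mathcal F_1(0)=-\frac12$. Hence $G=G_1\log D+G_2$, with $G_1,G_2$ smooth near $(x,x')=(0,0)$ and $G_1(0,0)=\frac1{4\pi}$.

Put $h=x-x'$ and $\delta=|x|+|x'|\ge|h|$. Since $r-r'=2h_2/(r+r')$, we have $D=p_1h_1^2+p_2h_2^2$, with $p_1,p_2$ smooth and equal to $1$ at $(0,0)$. So $\log(D/|h|^2)$ is a smooth function of $(x,x',h/|h|)$ which vanishes when its first two arguments do. Its $x$-derivatives of order $k=1,2$ are therefore $O(\delta|h|^{-k})$. The same bound holds for $(G_1-\frac1{4\pi})\nabla_x^k\log D$. The remaining terms, in which a derivative falls on $G_1$ or $G_2$, are $O(|h|^{1-k}+|\log|h||)=O(\delta^{1/2}|h|^{-k})$. Thus $\mathcal E=\nabla_x^\perp(G-\frac1{2\pi}\log|h|)$ has the required properties.
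\end{proof}

\subsection*{Construction of the Vortex}
\begin{proof}[Proof of Lemma~\ref{vortex}]
Let $\chi$ be a smooth even probability density which is positive exactly on $(-1,1)$, and let $\chi_\delta=\delta^{-1}\chi(\cdot/\delta)$ for a small $\delta>0$. We define $\Omega=\Omega(\rho)$ to vanish for large $\rho$ and to satisfy
\[
d\Omega=\left(-2\chi_\delta(\rho^2-\tfrac13)+\tfrac23\chi_\delta(\rho^2-1)\right)d(\rho^2).
\]
Then $\int\rho^2\,d\Omega=0$, which means that $\Omega$ has zero mean. Its velocity is $V=\varpi(\rho)y^\perp$. As $\delta\to0$, the function $\varpi$ converges uniformly to a Lipschitz function with values $\frac23$ at $\rho_1=3^{-1/2}$ and $0$ at $\rho_2=1$.

\emph{Reduction to eigenvalues.} The operator $-V\cdot\nabla$ generates the group of compositions with the flow of $V$. This flow preserves $B_2$ and has gradient $O(1+|\tau|)$, so the group has norm $O(1+|\tau|)$ on $\Hs$. The operator $\zeta\mapsto(K*\zeta)\cdot\nabla\Omega$ is bounded from $\Hs$ to $L^2(B_2)$ and hence compact on $\Hs$. So $L$ generates a group whose essential growth bound is at most zero. By~\cite[Proposition IV.2.12 and Theorem V.3.1]{EN}, the spectrum of $L$ in $\{\re\mu\ge0.12\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and $\|e^{\tau L}\|\le Ce^{\tau/8}$ on the kernel of the associated Riesz projection.

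Since $L$ commutes with rotations, each generalized eigenspace splits into modes. We have $L=0$ on mode $0$, and mode $-m$ is conjugate to mode $m$. Let $m\ge1$ and $\re\mu>0$. If $(L-\mu)\zeta=\tilde\zeta$ in mode $m$, then
\[
\zeta=-(\mu+im\varpi)^{-1}\big((K*\zeta)\cdot\nabla\Omega+\tilde\zeta\big).
\]
By induction along Jordan chains and elliptic regularity, all generalized eigenfunctions are smooth and of the form
\begin{equation}\label{form}
\zeta=\rho^{-1}\Omega'(\rho)\,k(\rho)\,e^{im\varphi},\qquad k\in L^2(|d\Omega|).
\end{equation}
The stream function of~\eqref{form} is $-\frac{1}{2m}e^{im\varphi}\int(\rho_</\rho_>)^mk(\rho')\,d\Omega(\rho')$, where $\rho_<$ and $\rho_>$ are the smaller and the larger of $\rho$ and $\rho'$. Hence $L$ acts on $k$ as $-i\mathcal A_m$, where
\[
\mathcal A_mk(\rho)=m\varpi(\rho)k(\rho)+\frac12\int\left(\frac{\rho_<}{\rho_>}\right)^mk(\rho')\,d\Omega(\rho').
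\]
It remains to locate the eigenvalues of $\mathcal A_m$ with imaginary part at least $0.12$.

\emph{Modes $m\ge3$.} The measure $d\Omega$ is carried by two layers, on each of which it has one sign, with masses $-2$ and $\frac23$. The skew-adjoint part of $\mathcal A_m$ on $L^2(|d\Omega|)$ is therefore exactly the interaction between the two layers. For small $\delta$, the ratio of radii in different layers is at most $0.58$. So this part has norm at most $\frac12(0.58)^3\sqrt{4/3}<0.12$, for all $m\ge3$, and there are no such eigenvalues.

\emph{Modes $m=1,2$.} We parametrize the layers by $\rho^2=\rho_l^2+\delta s$, with $l\in\{1,2\}$ and $|s|<1$. Then $L^2(|d\Omega|)$ becomes a fixed Hilbert space, on which $\mathcal A_m$ converges in norm as $\delta\to0$. On functions with mean zero in each layer, the limit is multiplication by a real constant in each layer. On functions which are constant in each layer, it is given by the matrices
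\[
\begin{pmatrix}-\frac13&\frac{1}{3\sqrt3}\\[2pt]-\frac1{\sqrt3}&\frac13\end{pmatrix}\quad(m=1),\qquad
\begin{pmatrix}\frac13&\frac19\\[2pt]-\frac13&\frac13\end{pmatrix}\quad(m=2).
\]
The first is nilpotent, and the second has the simple eigenvalues $\frac13\pm i\,3^{-3/2}$. For small $\delta$, the spectrum of $L$ in $\{\re\mu\ge0.12\}$ thus consists of a simple eigenvalue $\lambda$ of mode $2$, close to $3^{-3/2}-\frac i3$, and its conjugate. Note that $\frac16<3^{-3/2}<\frac15$.

\emph{The coupling constant.} Let $\Pi$ be the Riesz projection of $L$ at $\lambda$. On functions~\eqref{form} with $m=2$, it acts as the corresponding Riesz projection of $\mathcal A_2$, and $Q(\zeta)=2\pi\int\rho^2k\,d\Omega$. The function $\zeta_0=-\nabla^\perp(y^2)\cdot\nabla\Omega$ is of this form, with $k=2i\rho^2$. We claim that $Q(\Pi\zeta_0)\ne0$ for small $\delta$.

By norm convergence of the Riesz projections, it suffices to check this for the limit matrix, whose eigenvector is $(1,\sqrt3\,i)$. The vector representing $\rho^2$ is $(\frac13,1)$. Being real and nonzero, it has a nonzero component along this eigenvector. The functional $Q$ becomes $\frac{4\pi}{3}(k_2-k_1)$, which does not vanish on the eigenvector. This proves the claim, and we now fix $\delta$.

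We can thus normalize the eigenfunction by $Q(W)=1$ and define $a$ by $\Pi\zeta=a(\zeta)W$. By the Hahn--Banach theorem and a cutoff, $a$ is represented by a compactly supported $W^*\in H^1$. Both $a$ and $Q$ vanish on all modes other than $2$. This gives (i) and (ii). For (iii), the stream function of $g$ is harmonic in $B_3$, and its component of mode $2$ is $-\frac1{8\pi}y^2\int y'^{-2}g(y')\,dy'$. So (iii) holds with $\beta_0=-a(\zeta_0)/(8\pi)=-Q(\Pi\zeta_0)/(8\pi)\ne0$.
\end{proof}

\end{document}
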